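\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathfrak{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\Cor}{cor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Gal}{Gal}

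\title[Period-index in top cohomology in any dimension]{Period-index in top cohomology over function fields of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Tate's common slot lemma, and hence that period equals index, in the top cohomology of every infinite finitely generated field. For function fields of any dimension over a complete discretely valued field, we prove the same at every prime other than the residue characteristic. At the residue characteristic, we determine exactly the base fields over which the common slot lemma holds. They include all $p$-adic fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field and $m$ a positive integer. We write $H^i(F,\Z/m(j))$ for Galois cohomology with coefficients in $\mu_m^{\otimes j}$. If $p=\ch F$ divides $m$, the $p$-primary part is defined, following Kato, by logarithmic de Rham--Witt sheaves. An extension $L$ of $F$ \emph{splits} a class $\xi$ if $\xi_L=0$. The \emph{period} $\per(\xi)$ is the order of $\xi$. The \emph{index} $\ind(\xi)$ is the greatest common divisor of the degrees of its finite splitting fields, and is a multiple of the period.

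Over a number field, finitely many Brauer classes of period dividing $m$ have a common splitting field $F(\sqrt[m]{f})$. This is Tate's common slot lemma \cite{Tat}. For curves over local fields and surfaces over finite fields, period equals index in degree three by Parimala and Suresh \cite{PS10,PS16}, for prime periods away from the residue characteristic. Suresh \cite{Sur} treated curves over totally imaginary number fields, and curves over $p$-adic fields at the prime $p$, assuming the relevant roots of unity are present.

Now let $K$ be a complete discretely valued field with arbitrary residue field $k$. Harbater, Hartmann and Krashen \cite{HHK23} bounded indices over the function field $F$ of a curve over $K$. Dijols, Parimala, Ramdorai and Ure \cite[Theorems 4.3 and 4.8]{DPRU} obtained the sharp bound in top degree. If $\cd k=n$ and $m$ is prime to $\ch k$, they show that classes in $H^{n+2}(F,\mu_m)$ have index at most $m$, and they prove a common slot lemma. Dutta \cite{Dut} recently proved the analogue at the residue characteristic for the field $K$ itself. All these results concern transcendence degree at most one over a global or a complete field.

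In this paper the transcendence degree is arbitrary, and $m$ may be divisible by the residue characteristic. For a prime $\ell$, put
\[
c_\ell(k)=\begin{cases}\cd_\ell k&\text{if }\ell\neq\ch k,\\ 1+\log_\ell[k:k^\ell]&\text{if }\ell=\ch k.\end{cases}
\]
For example, a finite field has $c_\ell=1$ for all $\ell$. Let $F$ be finitely generated of transcendence degree $d$ over a field $K$, and suppose that we are in one of the following cases.
\begin{itemize}
\item[(L)] $K$ is complete and discretely valued, its residue field $k$ satisfies $c_\ell(k)\le n$ for all primes $\ell\mid m$, and $N=n+d+1$.
\item[(G)] $K$ is a global field, $m$ is arbitrary, and $N=d+2$.
\end{itemize}
Case (G) covers every infinite finitely generated field, formally real or not. Our main result, Theorem~\ref{thm:main}, is that \emph{every finite subset of $H^N(F,\Z/m(N-1))$ is split by one extension $F(\sqrt[m]{f})$ of degree $m$}. Period and index therefore agree in this group. For any other twist we still obtain a common splitting field of degree $m$ (Corollary~\ref{cor:index}). The main theorem of \cite{DPRU} is contained in case (L) with $d=1$ and $m$ prime to $\ch k$.

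For $\ell\neq\ch K$ and $n=c_\ell(k)$, the integer $N$ in (L) equals $\cd_\ell F$, with one exception. For some fields of mixed characteristic $(0,\ell)$, such as those with $k$ algebraically closed, one has $\cd_\ell F=N-1$. We show that the common slot lemma in top cohomology fails over precisely these base fields (Corollary~\ref{cor:exact}). Whether period equals index for a single class over them is left open.

The paper is arranged as follows. Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:lgp} proves the local-global principle that we need. In Section~\ref{sec:slot} we construct $f$. As in \cite{DPRU}, it is a semilocal equation of a divisor on a model. Neither resolution of singularities nor alterations of degree prime to the residue characteristic are available in our generality, so we use a tropical compactification instead. At the residue characteristic, the key point is that top classes are generated by multiples of unramified characters, and these are annihilated by principal units. Section~\ref{sec:main} contains the main theorems, and Section~\ref{sec:open} the questions that remain.

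\section{Preliminaries}\label{sec:prelim}

\subsection{Cohomological dimension}
We use the following facts from \cite[I.3, II.2, II.4]{Ser}. For a field extension $F/K$ one has $\cd_\ell F\le\cd_\ell K+\trdeg_KF$. Equality holds if $F/K$ is finitely generated, $\ell\ne\ch K$ and $\cd_\ell K<\infty$. Corestriction to $F$ from a finite separable extension is surjective on $\ell$-primary cohomology in degrees $\ge\cd_\ell F$. A field of characteristic $p$ has $\cd_p\le1$. A function field in $d$ variables over $\R$ has $\cd_\ell\le d$ if $\ell$ is odd or if the field has no ordering.

If $K$ is henselian and discretely valued, with residue field $k$, then $\cd_\ell K=\cd_\ell k+1$ for $\ell\ne\ch k$. In mixed characteristic we need Kato's theorem.

\begin{thm}[\cite{Kat}]\label{thm:kato}
Let $K$ be a henselian discretely valued field of characteristic $0$, with residue field $k$ of characteristic $p$ and $[k:k^p]=p^r\le\infty$. Then $r+1\le\cd_pK\le r+2$. If $k$ is separably closed, then $\cd_pK=r+1$.
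\end{thm}

\subsection{Milnor $K$-theory}
We write $K_j(F)$ for Milnor $K$-theory. The norm residue theorem of Rost and Voevodsky \cite{Voe11} identifies $K_j(F)/m$ with $H^j(F,\Z/m(j))$ for $m$ invertible in $F$. In characteristic $p$, the same holds for powers of $p$ by the Bloch--Gabber--Kato theorem \cite[\S2]{BK}; in particular $K_j(F)/p$ embeds in $\Omega^j_F$. These theorems have the following standard consequences.

\begin{lemma}\label{lem:BK}\leavevmode
\begin{enumerate}
\item For $m'\mid m$, the group $H^i(F,\Z/m'(i-1))$ maps isomorphically onto the $m'$-torsion of $H^i(F,\Z/m(i-1))$.
\item Suppose $c_\ell(k)\le n$. Put $n'=n$ if $\ell\ne\ch k$ and $n'=n-1$ if $\ell=\ch k$. Then $K_j(\kappa)$ is $\ell$-divisible for every extension $\kappa/k$ and every $j>n'+\trdeg_k\kappa$.
\item If $p\neq \ch F$ and the absolute Galois group $G_F$ is pro-$p$, then the kernel of $K_j(F)/p\to K_j(F(\sqrt[p]{f}))/p$ consists of the multiples of $\{f\}$ \cite[Proposition 5.2]{Voe03}.
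\end{enumerate}
\end{lemma}

We also need a special case of Bloch's moving lemma.

\begin{lemma}\label{lem:moving}
Let $F/E$ be finitely generated of transcendence degree $e<q$. Then $K_q(F)$ is generated by norms, from finite extensions of $F$, of symbols $\{g_1,\dots,g_q\}$ such that the closure of the point $(g_1,\dots,g_q)$ in $(\mathbb P^1_E)^q$ is disjoint from $\{0,\infty\}^q$.
\end{lemma}

\begin{proof}
Put $\square=\mathbb P^1\setminus\{1\}$, with faces $0$ and $\infty$. By \cite{Tot} we have $CH^q(F,q)\cong K_q(F)$, where a closed point of $\square^q_F$ maps to the norm of the symbol of its coordinates. Let $Y$ be a projective $E$-variety with function field $F$. For every open $U\subset Y$, the restriction map of cycle complexes $z^q(Y,\bullet)\to z^q(U,\bullet)$ has acyclic cokernel \cite{Blo}; see \cite[\S4]{Lev} for the comparison of cubical and simplicial complexes. Passing to the limit over $U$, we see that every element of $CH^q(F,q)$ is represented by the generic fibre of an element of $z^q(Y,q)$.

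A component of such an element has codimension $q$ in $Y\times\square^q$ and meets all faces properly. Since $e<q$, it misses $Y\times\{0,\infty\}^q$. Its image in $\square_E^q$ is closed, because $Y$ is proper. The lemma follows.
\end{proof}

\subsection{Valuations and Jannsen's theorem}
Valuations may have any rank. For a valuation $x$ of $F$, we denote the valuation ring, its maximal ideal and the henselization by $\OO_x$, $\mm_x$ and $F_x$. When $F$ contains a given henselian field $(K,v)$, we write $V(F)$ for the set of valuations of $F$ extending $v$. Viewed as a closed subset of $\{0,1\}^F$, it is compact, and the conditions $a\in\OO_x$ and $a\in\mm_x$ are both open.

\begin{thm}[{\cite[Theorem 0.1]{Jan}}]\label{thm:jannsen}
Let $F$ be a function field in $d$ variables over a global field $K$ that is separably closed in $F$. For a place $v$ of $K$ with completion $\widehat K_v$, let $F\widehat K_v$ be the fraction field of $F\otimes_K\widehat K_v$. If $m$ is invertible in $K$, restriction gives an injection
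\[
H^{d+2}(F,\Z/m(d+1))\longrightarrow\bigoplus_vH^{d+2}(F\widehat K_v,\Z/m(d+1)).
\]
\end{thm}

\section{A local-global principle over henselian fields}\label{sec:lgp}

This section proves the following tool.

\begin{thm}\label{thm:lgp}
Let $(K,v)$ be henselian of rank one, let $F/K$ have finite transcendence degree $d$, and let $m$ be invertible in $K$. If $i>d$ and $\xi\in H^i(F,\Z/m(i-1))$ splits over $F_x$ for all $x\in V(F)$, then $\xi=0$.
\end{thm}

For curves over complete discretely valued fields, results of this kind are due to Harbater, Hartmann and Krashen \cite{HHK14}. For the top degree over local fields, away from the residue characteristic, compare Kerz and Saito \cite{KS}. Our use of Berkovich curves for patching follows the point of view of Mehmeti \cite{Meh}.

\subsection{Reductions}
We argue by induction on $d$. For $d=0$ the field $F$ is itself henselian. For the rest of the section we let $d\geq1$ and assume the theorem in smaller transcendence degrees, over all base fields.

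By Lemma~\ref{lem:BK}(a) we may assume that $m=\ell$ is prime. The hypothesis on $\xi$ survives extension of $K$ and $F$. By restriction and corestriction we may assume $\mu_\ell\subset K$, and we write $H^i(F)=H^i(F,\Z/\ell)$. Purely inseparable extensions do not change these groups, so we may take $K$ perfect.

The completion $\widehat K$ is then a regular extension of $K$. It is a union of function fields of smooth $K$-varieties $T$ having a $\widehat K$-point. Each $T$ has a $K$-point, by the implicit function theorem and because $K$ is dense and algebraically closed in $\widehat K$. So $H^i(F)\to H^i(F(T))$ is injective. Replacing $F$ by the fraction field of $F\otimes_K\widehat K$, we may assume that $K$ is complete.

\begin{lemma}\label{lem:trivial}
A class $\xi$ as in Theorem~\ref{thm:lgp} also splits over $F_x$ for every nontrivial valuation $x$ of $F$ that is trivial on $K$.
\end{lemma}

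\begin{proof}
Let $\kappa$ be the residue field and $\Gamma$ the value group. Choose $t_1,\dots,t_s\in F^\times$ whose values form a basis of $\Gamma/\ell\Gamma$. Abhyankar's inequality gives $\trdeg_K\kappa<d$ and $\trdeg_K\kappa\le d-s$. Since $\ell$ is invertible in $\kappa$, we can write uniquely
\[
\xi_{F_x}=\sum_{J\subset\{1,\dots,s\}}\xi_J\cup(t_J),\qquad \xi_J\in H^{i-|J|}(\kappa),
\]
where $(t_J)$ is the symbol with entries $t_j$, $j\in J$ \cite[\S3]{Wad}.

Let $y\in V(\kappa)$. The unramified extension of $F_x$ with residue field $\kappa_y$ is henselian for the composite of $x$ and $y$. This composite extends $v$, so that field splits $\xi$. By uniqueness of the decomposition, $\kappa_y$ splits every $\xi_J$. Since $i-|J|>\trdeg_K\kappa$, induction gives $\xi_J=0$.
\end{proof}

\subsection{Berkovich curves}
Let $E$ be a function field in one variable over $K$, and let $X_E$ be the Berkovich space of its regular projective model \cite[Chapters 3 and 4]{Ber}. It is compact, Hausdorff and connected. A point of $X_E$ is either a closed point of the model or an absolute value of $E$ extending that of $K$. In both cases we regard it as a valuation of rank one on $E$. If $E'/E$ is finite Galois, the fibres of $X_{E'}\to X_E$ are the Galois orbits, and the stabilizers are the decomposition groups.

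For an open set $U\subset X_E$, let $U_{E'}$ be its preimage in $X_{E'}$, and put
\[
\A(U)=\varinjlim_{E'}\ \{\text{locally constant functions }U_{E'}\to\Z/\ell\},
\]
where $E'$ runs over the finite Galois extensions of $E$. This is a discrete $G_E$-module. It is a filtered union of permutation modules: a finite $G_E$-stable set of functions determines a finite partition into open sets, and $G_E$ permutes their characteristic functions.

Let $F$ be any field containing $E$. We say that $\gamma\in H^i(F)$ \emph{vanishes on $U$} if its image in $H^i(F,\A(U))$ is zero. This property passes to open subsets and to finite disjoint unions. We call $\gamma$ \emph{locally trivial} if it vanishes on a neighbourhood of each point of $X_E$.

\begin{lemma}\label{lem:curve}\leavevmode
\begin{enumerate}
\item Let $w\in X_E$. If every residue field of $F\otimes_EE_w$ splits $\gamma$, then $\gamma$ vanishes on a neighbourhood of $w$.
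\item If $\gamma$ is locally trivial, it vanishes on the complement of a finite set $S$. One can choose $S$ disjoint from any given finite set.
\item If $X_E=U\cup U'$ with $U,U'$ open, there is an exact sequence
\[
0\to\Z/\ell\to\A(U)\oplus\A(U')\to\A(U\cap U')\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The spectrum of $F\otimes_EE_w$ is profinite. By compactness, $\gamma$ dies on $F\otimes_EE_1$ for some finite subextension $E_1$ of $E_w/E$. Let $E'$ be its Galois closure, with group $G$. Some $w'\in X_{E'}$ above $w$ has a stabilizer $D$ that fixes $E_1$. By Shapiro's lemma, $\gamma$ dies in $H^i(F,\mathrm{Map}(G/D,\Z/\ell))$.

Separate the points above $w$ by disjoint neighbourhoods that are permuted by $G$. For a small neighbourhood $U$ of $w$, this gives a continuous equivariant map $U_{E'}\to G/D$. Hence $\Z/\ell\to\A(U)$ factors through $\mathrm{Map}(G/D,\Z/\ell)$.

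(b) The sets $\{|g|<\rho\}$, with $g\in E$ nonconstant and $\rho>0$, form a subbasis of the topology. The boundary of such a set lies in the finite fibre of $g$ over the Gauss point of radius $\rho$. These fibres are disjoint for different $\rho$. Decreasing the radii slightly, we see that every point has arbitrarily small open neighbourhoods whose boundaries are finite and avoid the given set.

Cover $X_E$ by finitely many such sets $W_j$ on which $\gamma$ vanishes, and let $S$ be the union of their boundaries. Then $X_E\setminus S$ is the disjoint union of the open sets $W_j\setminus(S\cup W_1\cup\dots\cup W_{j-1})$.

(c) Exactness on the left and in the middle holds because every $X_{E'}$ is connected. A locally constant function $c$ on $(U\cap U')_{E'}$ is the gluing datum of a topological $\Z/\ell$-torsor on $X_{E'}$. This torsor is a finite \'etale analytic cover, so it is algebraic by GAGA \cite[\S3.4]{Ber}. It becomes trivial after enlarging $E'$, and then $c$ is a difference of functions on $U_{E'}$ and $U'_{E'}$.
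\end{proof}

We write $\partial$ for the connecting maps of the sequence in (c).

\begin{lemma}\label{lem:cup}
Let $\chi\in H^1(E)$ be locally trivial, and suppose $\trdeg_EF\le d-1$. Then $\chi\cup\beta=0$ for every $\beta\in H^q(F)$ with $q\ge d$.
\end{lemma}

\begin{proof}
We may assume that $F/E$ is finitely generated. By the projection formula, we may assume that $\beta=(g_1,\dots,g_q)$ is a symbol as in Lemma~\ref{lem:moving}. By Lemma~\ref{lem:curve}(b) there are pairwise disjoint finite sets $S_1,\dots,S_{q+1}\subset X_E$ such that $\chi$ vanishes on the complement of each of them.

Let $w$ be a point of one of these sets. For each choice of signs, some polynomial over $E$ with constant term $1$ vanishes at $(g_1^{\pm1},\dots,g_q^{\pm1})$. Choose a nonzero $\varepsilon_w\in\mm_w$ whose products with all coefficients of these polynomials lie in $\mm_w$. If $x$ is a valuation of $F$ extending $w$, no choice of signs puts all the $g_k^{\pm1}$ in $\varepsilon_w\OO_x$. Hence
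\begin{equation}\label{eq:bounded}
\text{there is an index }k=k(x)\text{ with }g_k,\,g_k^{-1}\in\varepsilon_w^{-1}\OO_x .
\end{equation}

By weak approximation, choose $a_0=0,a_1,\dots,a_q,a_{q+1}=1$ in $E$ such that, for all $s$ and all $w\in S_s$,
\[
a_j\in\ell^2\varepsilon_w\mm_w\quad(j<s),\qquad 1-a_j\in\ell^2\varepsilon_w\mm_w\quad(j\ge s).
\]
We can arrange that all the elements $\varphi_{j,k}=1+a_j(g_k-1)$ are nonzero. Put $u_{j,k}=\varphi_{j,k}/\varphi_{j-1,k}$, so that $g_k=\prod_{j=1}^{q+1}u_{j,k}$.

Let $x$ extend $w\in S_s$, and let $k=k(x)$. By \eqref{eq:bounded} we have $\varphi_{j,k}\in1+\ell^2\mm_x$ for $j<s$, and
\[
\varphi_{j,k}/g_k=1+(1-a_j)(g_k^{-1}-1)\in1+\ell^2\mm_x\qquad\text{for } j\ge s.
\]
By Hensel's lemma, $u_{j,k}$ is an $\ell$-th power in $F_x$ for every $j\ne s$.

Now expand $\beta$ as a sum of symbols $\beta'=(u_{j_1,1},\dots,u_{j_q,q})$. Given $\beta'$, choose $s\in\{1,\dots,q+1\}$ different from $j_1,\dots,j_q$. Then $F_x$ splits $\beta'$ for every $x$ extending a point $w\in S_s$. The induction hypothesis, applied over $E_w$, shows that each residue field of $F\otimes_EE_w$ splits $\beta'$. By Lemma~\ref{lem:curve}(a), there is a neighbourhood $U'$ of $S_s$ on which both $\beta'$ and $\chi$ vanish.

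Put $U=X_E\setminus S_s$. Since $\chi$ vanishes on $U$ and on $U'$, we have $\chi=\partial c$ with $c\in H^0(E,\A(U\cap U'))$. Since $\beta'$ vanishes on $U\cap U'$, we have $c\cup\beta'=0$. Therefore $\chi\cup\beta'=\partial(c\cup\beta')=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lgp}]
Choose $t\in F$ transcendental over $K$, and put $E=K(t)$. Let $w\in X_E$. A valuation $x$ of $F$ extending $w$ either extends $v$, or is nontrivial and trivial on $K$. By hypothesis and Lemma~\ref{lem:trivial}, $F_x$ splits $\xi$. By induction over $E_w$, so does every residue field of $F\otimes_EE_w$. Thus $\xi$ is locally trivial on $X_E$.

By Lemma~\ref{lem:curve}(b), $\xi$ vanishes on the complement $U$ of a finite set. It also vanishes on a neighbourhood $U'$ of that set. Hence $\xi=\partial\eta$ with $\eta\in H^{i-1}(F,\A(U\cap U'))$.

The class $\eta$ comes from a permutation submodule. By Shapiro's lemma it is a sum of classes $\Cor_{FE'/F}(c\cup\beta)$, where $E'/E$ is finite separable, $c\in H^0(E',\A(U\cap U'))$ and $\beta\in H^{i-1}(FE')$. So $\xi$ is a sum of classes $\Cor_{FE'/F}(\partial c\cup\beta)$. Each $\partial c\in H^1(E')$ vanishes on $U_{E'}$ and on $U'_{E'}$, and so is locally trivial. As $i-1\ge d$, Lemma~\ref{lem:cup} gives $\xi=0$.
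\end{proof}

\section{A common slot at all valuations}\label{sec:slot}

Fix $n$ and $d$, and put $N=n+d+1$. Given a prime $\ell$ and a residue field $k$ with $c_\ell(k)\le n$, let $n'$ be as in Lemma~\ref{lem:BK}(b), and put
\begin{equation}\label{eq:h}
h=n'+d+1=\begin{cases}N&\text{if }\ell\ne\ch k,\\N-1&\text{if }\ell=\ch k.\end{cases}
\end{equation}

\subsection{Decomposition of top classes}
We write $K^{\ur}$ for the maximal unramified extension of a henselian field $K$.

\begin{lemma}\label{lem:decomp}
Let $K$ be henselian and discretely valued, with residue field $k$. Let $m$ be a power of a prime $\ell\neq\ch K$ with $c_\ell(k)\le n$, and let $\trdeg_KF=d$. Then $H^N(F,\Z/m(N-1))$ is generated by classes
\[
\Cor_{M/F}\big(\theta\cup(a_1,\dots,a_h)\big),
\]
where $M\subset FK^{\ur}$ is finite over $F$, the $a_i$ lie in $M^\times$, and $\theta\in H^{N-h}(M,\Z/m(N-1-h))$ satisfies
\begin{equation}\label{eq:theta}
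\theta\cup(u)=0\ \text{ over }M_x\qquad\text{for all }x\in V(M)\text{ and }u\in1+\mm_x .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\ell\ne\ch k$, and put $M=F(\mu_m)$. As $\cd_\ell F\le N$, corestriction from $M$ is surjective in degree $N$. Let $\theta$ be a generator of $H^0(M,\Z/m(-1))$, and apply the norm residue theorem. Condition \eqref{eq:theta} holds because $u$ is an $m$-th power in $M_x$.

Now suppose that $\ell=\ch k$. Put $F'=FK^{\ur}$ and $\Delta=\Gal(F'/F)$. Then $\Delta$ is a closed subgroup of $G_k$, so $\cd_\ell\Delta\le1$. Theorem~\ref{thm:kato} gives $\cd_\ell K^{\ur}\le n$, and so $\cd_\ell F'\le n+d=h$. The Hochschild--Serre spectral sequence yields
\[
H^{h+1}(F,\Z/m(h))\cong H^1\big(\Delta,H^h(F',\Z/m(h))\big)=H^1(\Delta,K_h(F')/m).
\]
This isomorphism is compatible with corestriction and, up to sign, with cup products.

A symbol whose entries lie in a finite subextension $M$ defines a map from the permutation module $(\Z/m)[\Delta/\Gal(F'/M)]$ to $K_h(F')/m$. The sum of these maps is surjective, and $H^1(\Delta,-)$ is right exact on $\ell$-primary modules. Shapiro's lemma now gives the required generators, with $\theta\in H^1(\Gal(F'/M),\Z/m)$.

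Such a character $\theta$ defines an unramified cyclic extension of $M_x$. Choose an integral element $\lambda$ of trace $1$ in this extension. By Hensel's lemma, $u$ is the norm of $1+c\lambda$ for some $c$ in the maximal ideal of $M_x$. So the cyclic algebra $\theta\cup(u)$ is split.
\end{proof}

\subsection{A model}
For the rest of this section, $K$ is a field with a finite nonempty set $\cS$ of normalized discrete valuations. The residue fields are denoted by $k_v$ and the henselizations by $K_v$. We put $R=\bigcap_{v\in\cS}\OO_v$ and choose $\pi\in R$ with $v(\pi)=1$ for all $v\in\cS$. The field $F$ is finitely generated over $K$, of transcendence degree $d$.

The next lemma replaces a normal crossings model. It adapts the arguments of Bieri and Groves \cite{BG} and the tropical compactifications of Tevelev \cite{Tev}.

\begin{lemma}\label{lem:model}
Let $B\subset F^\times$ be a finite set containing $\pi$. There are an integral projective $R$-scheme $\Y$ with function field $K(B)$, finitely many effective Cartier divisors $D_i$ on $\Y$, and integers $n_i(b)$ for $b\in B$, with the following properties. Let $y\in\Y$ lie over $v\in\cS$. Let $s(y)$ be the number of indices $i$ with $y\in D_i$, and put $z(y)=\trdeg_{k_v}\kappa(y)$.
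\begin{enumerate}
\item The Cartier divisor of $b\in B$ is $\sum n_i(b)D_i$. For fixed $b$, the integers $n_i(b)$ with $y\in D_i$ are all $\ge0$ or all $\le0$.
\item We have $s(y)+z(y)\le d+1$. The set $\cP$ of points $y$ where equality holds is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
For each subset $J\subset B\setminus\{\pi\}$ with $d+1$ elements, fix a nonzero polynomial relation $\sum_\alpha c_\alpha\prod_{b\in J}b^{\alpha_b}=0$ over $K$. In $\R^B$, with coordinates $w_b$, consider the coordinate hyperplanes and the hyperplanes
\begin{equation}\label{eq:hyper}
\sum_{b\in J}(\alpha_b-\alpha'_b)w_b+v(c_\alpha/c_{\alpha'})\,w_\pi=0,
\end{equation}
for all $J$, all $v\in\cS$ and all $\alpha\ne\alpha'$ with $c_\alpha c_{\alpha'}\ne0$. They cut out a projective fan. Choose a smooth projective refinement of it \cite[Theorem 11.1.9]{CLS}.

The associated toric scheme over $R$ contains $\mathbb G_m^B$, which has the $F$-point $(b)_{b\in B}$. Let $\Y$ be the reduced closure of the image of this point. Let the $D_i$ be the restrictions of the toric boundary divisors, and let $n_i(b)$ be the $b$-coordinate of the primitive generator of the $i$-th ray. Each cone lies on one side of each coordinate hyperplane, which gives (a).

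For (b), we first show that $s(y)\le d+1$. The point $y$ lies in the torus orbit of a cone $\tau$ of dimension $s(y)$. Choose a discrete valuation $x$ of $K(B)$ dominating $\OO_{\Y,y}$. It restricts to $x(\pi)v$ on $K$, and the vector $(x(b))_b$ lies in the relative interior of $\tau$. In the relation attached to $J$, two terms have the same value under $x$. So this vector lies on one of the hyperplanes \eqref{eq:hyper} attached to $J$. Since $\tau$ lies on one side of that hyperplane, it is contained in it. Thus, on the span of $\tau$, any $d+1$ of the coordinates $w_b$ with $b\neq\pi$ are linearly dependent modulo $w_\pi$. Hence $\dim\tau\le d+1$.

We now use induction on $z(y)$. If $z(y)>0$, the closure of $y$ is projective of positive dimension, so it is not contained in the affine orbit of $\tau$. It therefore meets some $D_i$ that does not contain $y$. A generic point $y'$ of the intersection has $z(y')=z(y)-1$ and $s(y')\ge s(y)+1$. This proves the inequality.

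Finally, a point of $\cP$ is a generic point of the intersection of a closed fibre of $\Y$ with a torus orbit. There are finitely many such points.
\end{proof}

\subsection{Construction of the slot}
Let $v\in\cS$, let $\ell$ be a prime with $c_\ell(k_v)\le n$, and let $M$ be an algebraic extension of $F$ containing $K_v$. With $h$ as in \eqref{eq:h}, we call a symbol $\{a_1,\dots,a_h\}\in K_h(M)$ \emph{admissible} if $x(a_i)\in x(F^\times)$ for all $i$ and all $x\in V(M)$.

\begin{prop}\label{prop:slot}
Suppose we are given finitely many admissible symbols $\sigma$, each with its own $v$, $\ell$ and $M$. There is $f\in F^\times$ with the following properties.
\begin{enumerate}
\item For each $\sigma$, each $x\in V(M)$ and each power $m$ of $\ell$, the symbol $\sigma$ lies in the ideal of $K_*(M)$ generated by $m$, by $\{f\}$ and by the $\{u\}$ with $u\in1+\mm_x$.
\item The element $f$ is a uniformizer for some discrete valuation of $F$.
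\item If $K$ is a number field, $f$ is negative in every ordering of $F$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Choice of $B$.} Let $a$ be an entry of one of the symbols, and let $x\in V(M)$. There is $b\in F^\times$ such that $a/b$ is a unit at $x$. Since $M/F$ is algebraic, there are elements $c_j\in F^\times$, units at $x$, whose residues are the nonzero coefficients of a monic equation for the residue of $a/b$. These conditions on $x$ are open, so by compactness finitely many choices of $b$ and $c_j$ serve for all $x$.

Let $B$ consist of $\pi$ and all these elements, for all entries $a$. Fix also an extension $x_0$ to $F$ of a Gauss valuation above some $v\in\cS$. Add to $B$ a uniformizer $\varpi$ of $x_0$, and $d$ units at $x_0$ whose residues are algebraically independent over $k_v$.

\emph{Choice of $f$.} Apply Lemma~\ref{lem:model}, and let $D$ be the sum of those $D_i$ with $n_i(\pi)>0$. The finite set $\cP$ lies in an affine open subset of $\Y$, and line bundles on a semilocal scheme are trivial. So there is $f\in K(B)^\times$ that is a local equation for $D$ at every point of $\cP$. This is the only property of $f$ used in proving (a) and (b).

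At a point $y\in\cP$ the element $\pi$ lies in the maximal ideal. By Lemma~\ref{lem:model}(a), it follows that $y\in D$ and that $f$ divides $\pi$ in $\OO_{\Y,y}$. If $K$ is a number field, take a positive integer $c\in\pi^2R$ and replace $f$ by $f-c(1+f^2)$. This changes $f$ by a unit at each point of $\cP$, and it ensures (c).

The centre $y_0$ of $x_0$ on $\Y$ has $s(y_0)\geq1$. By Lemma~\ref{lem:model}(a), an element of $B$ that is a unit at a valuation is also a unit at its centre. Hence $z(y_0)=d$, so $y_0\in\cP$ and $s(y_0)=1$. Then $\varpi$ is a unit times a power of $f$ at $y_0$, which proves (b).

\emph{Proof of (a).} Let $y$ be the centre of $x$ on $\Y$, and put $s=s(y)$ and $z=z(y)$. Let $t_1,\dots,t_s$ be local equations of the $D_i$ through $y$. Let $\kappa$ be the algebraic closure of $\kappa(y)$ in the residue field of $x$, and let $W\subset M^\times$ be the group of units at $x$ whose residues lie in $\kappa$. By the choice of $B$ and Lemma~\ref{lem:model}(a), each entry of $\sigma$ is an element of $W$ times a Laurent monomial in the $t_i$.

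Let $I$ be the ideal generated by $m$ and the $\{u\}$ with $u\in1+\mm_x$. Lifting units gives a ring homomorphism $K_*(\kappa)/m\to K_*(M)/I$. By Lemma~\ref{lem:BK}(b),
\begin{equation}\label{eq:units}
\text{a symbol with more than }n'+z\text{ entries in }W\text{ lies in }I .
\end{equation}

Expand $\sigma$ using $\{t_i,t_i\}=\{t_i,-1\}$. We obtain a combination of symbols in which each $t_i$ occurs at most once and all other entries lie in $W$. Each of them has at least $h-s$ entries in $W$. By Lemma~\ref{lem:model}(b) we have $h-s\ge n'+z$, with equality only if $y\in\cP$. Thus $\sigma\in I$ if $y\notin\cP$.

If $y\in\cP$, then $\sigma\equiv\{t_1,\dots,t_s\}\gamma$ modulo $I$, where $\gamma$ is a combination of symbols of length $n'+z$ with entries in $W$. After renumbering, $f=ut_1\cdots t_{s'}$ with $u\in W$ and $1\le s'\le s$. Now \eqref{eq:units} gives
\[
\{f,t_2,\dots,t_s\}\gamma\equiv\{t_1,t_2,\dots,t_s\}\gamma\equiv\sigma\pmod I,
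\]
because the remaining terms have one further entry, $u$ or $-1$, in $W$.
\end{proof}

\begin{prop}\label{prop:split}
Let $m$ be invertible in $K$, and suppose $c_\ell(k_v)\le n$ for all $v\in\cS$ and $\ell\mid m$. Suppose that $j=N-1$ or that $m$ is prime. Consider finitely many classes $\xi\in H^N(FK_v,\Z/m(j))$, each over some compositum $FK_v$ with $v\in\cS$. There is $f\in F^\times$, satisfying (b) and (c) of Proposition~\ref{prop:slot}, such that each $\xi$ splits over every finite extension $L$ of $FK_v$ in which $f$ is an $m$-th power.
\end{prop}

\begin{proof}
Suppose first that $j=N-1$. Apply Lemma~\ref{lem:decomp} over $K_v$ to each primary component of each $\xi$. We obtain finitely many classes $\Cor_{M/FK_v}(\theta\cup\sigma)$. The extension $FK_v^{\ur}/F$ is unramified at every valuation extending that of $K_v$. So it does not enlarge the value group, and the symbols $\sigma$ are admissible. Choose $f$ by Proposition~\ref{prop:slot}.

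By the double coset formula, it suffices to show that $\theta\cup\sigma$ splits over every compositum $M'=LM$. Let $x\in V(M')$. Proposition~\ref{prop:slot}(a) and \eqref{eq:theta} show that $\theta\cup\sigma$ is a multiple of $(f)$ over $M_x$. It therefore splits over $M'_x$. Since $N>d$, Theorem~\ref{thm:lgp} shows that it splits over $M'$.

Now let $m=\ell$ be prime and $j$ arbitrary. It suffices to split $\xi$ over $L(\mu_\ell)$, and the twist is immaterial once $\mu_\ell$ is adjoined. Apply Lemma~\ref{lem:decomp} over $K_v(\mu_\ell)$. The resulting fields $M$ lie in $FK_v^{\ur}(\mu_\ell)$, so their ramification indices over $F$ divide $\ell-1$. Raising each entry of $\sigma$ to the power $\ell-1$ makes $\sigma$ admissible, and changes it modulo $\ell$ only by a sign. We conclude as before.
\end{proof}

\section{The main theorems}\label{sec:main}

\begin{thm}\label{thm:main}
Let $F$ be finitely generated of transcendence degree $d$ over $K$, and let $m\ge1$. Assume one of the following.
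\begin{itemize}
\item[(L)] $K$ is complete and discretely valued, its residue field $k$ satisfies $c_\ell(k)\le n$ for all primes $\ell\mid m$, and $N=n+d+1$.
\item[(G)] $K$ is a global field and $N=d+2$.
\end{itemize}
Then, for every finite subset of $H^N(F,\Z/m(N-1))$, there is $f\in F^\times$ such that $F(\sqrt[m]{f})$ has degree $m$ over $F$ and splits all its elements. If $m$ is a prime different from $\ch K$, the same holds for $H^N(F,\Z/m(j))$ with any $j$.
\end{thm}

\begin{proof}
Let $m'$ be the largest divisor of $m$ that is invertible in $K$. We first split the components with coefficients in $\Z/m'(j)$, taking $f$ from Proposition~\ref{prop:split}. As $f$ is a uniformizer, $L=F(\sqrt[m]{f})$ has degree $m$ by Eisenstein's criterion. In case (L), the proposition applies directly, with $\cS$ consisting of the valuation of $K$.

In case (G), take $n=1$. We may assume that $K$ is separably closed in $F$. Suppose $j=N-1$. By Theorem~\ref{thm:jannsen}, there is a finite nonempty set $\cS$ of finite places such that the classes split over $F\widehat K_v$ for all finite $v\notin\cS$. Apply Proposition~\ref{prop:split} to their restrictions to the fields $FK_v$ with $v\in\cS$.

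Let $K'$ be the separable closure of $K$ in $L$. By the choice of $\cS$ and $f$, the classes split over $L\widehat{K'}_{v'}$ for every finite place $v'$ of $K'$. If $m$ is even and $K$ is a number field, then $L$ contains $\sqrt f$, so it has no ordering by Proposition~\ref{prop:slot}(c). Hence, for archimedean $v'$ and any $\ell\mid m$, the field $L\widehat{K'}_{v'}$ has $\cd_\ell\le d$, and the classes split there too. Theorem~\ref{thm:jannsen} for $L/K'$ shows that $L$ splits them. For $m=\ell$ prime and arbitrary $j$, apply Theorem~\ref{thm:jannsen} to $F(\mu_\ell)$ and $L(\mu_\ell)$ instead, and use that $[L(\mu_\ell):L]$ is prime to $\ell$.

It remains to treat the component with coefficients in $\Z/p^a(N-1)$, where $p=\ch K$ and $m=m'p^a$. This group is generated by products of characters with elements of $K_{N-1}(F)$ \cite{Kat}. In both cases we have $[F:F^p]\le p^{N-1}$ and $f\notin F^p$. Hence $\Omega_F^{N-1}=df\wedge\Omega_F^{N-2}$, and this space maps to zero over $F(\sqrt[p]{f})$. So the image of $K_{N-1}(F)$ in $K_{N-1}(F(\sqrt[p]{f}))$ consists of multiples of $p$. Repeating this $a$ times shows that $F(\sqrt[p^a]{f})$ splits the whole component.
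\end{proof}

\begin{cor}\label{cor:index}
Assume (L) or (G).
\begin{enumerate}
\item Every $\xi\in H^N(F,\Z/m(N-1))$ satisfies $\ind(\xi)=\per(\xi)$.
\item If $m$ is invertible in $K$ and $j\in\Z$, every finite subset of $H^N(F,\mu_m^{\otimes j})$ has a common splitting field of degree $m$.
\end{enumerate}
\end{cor}

\begin{proof}
For (a), use Lemma~\ref{lem:BK}(a) to apply the theorem with $\per(\xi)$ in place of $m$.

For (b), we argue by induction on $m$, as in \cite[Lemma 3.4]{DPRU}. For a prime $\ell\mid m$ there is an exact sequence
\[
0\to\Z/\ell(j)\to\Z/m(j)\to\Z/(m/\ell)(j)\to0 .
\]
By induction, over an extension of degree $m/\ell$ the classes come from cohomology with coefficients in $\Z/\ell(j)$. By the theorem, a further extension of degree $\ell$ splits them.
\end{proof}

We next show that the common slot lemma fails in mixed characteristic when $N$ is lowered by one. The idea of detecting such a failure in characteristic $p$ comes from Chapman and Tignol \cite{CT}, who used a dyadic valuation to find Pfister forms over $\mathbb C(x_1,\dots,x_n)$ that are not linked.

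\begin{thm}\label{thm:sharp}
Let $K$ be a field of characteristic $0$ with a normalized discrete valuation $v$. Suppose that the residue field $k$ has characteristic $p$, that $[k:k^p]=p^r<\infty$, and that $v(p)\ge3p$. Let $F/K$ be finitely generated of transcendence degree $d$, and put $q=r+d+1$. Then there are $p^q$ symbols in $H^q(F,\mu_p^{\otimes q})$ such that every finite extension splitting all of them has degree divisible by $p^2$.
\end{thm}

\begin{proof}
Let $E$ be the completion of $F$ at an extension of a Gauss valuation. Its residue field has a $p$-basis with $q-1$ elements. Lift it to $y_1,\dots,y_{q-1}\in F$, and let $y_0\in F$ be a uniformizer. Put $\sigma_0=\{y_0,\dots,y_{q-1}\}$. For each nonzero $\alpha\in\{0,\dots,p-1\}^q$, put
\[
g_\alpha=y_0^{p+\alpha_0}y_1^{\alpha_1}\cdots y_{q-1}^{\alpha_{q-1}} .
\]
Choose $i$ with $\alpha_i\neq0$, and let $\sigma_\alpha$ be obtained from $\sigma_0$ by replacing $y_i$ with $1-g_\alpha$.

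Suppose that an extension of degree not divisible by $p^2$ splits all the $\sigma_\alpha$. Then the same is true over $E$. The maximal tamely ramified extension of $E$ has pro-$p$ absolute Galois group. Over it, the symbols are therefore split by adjoining one $p$-th root $\sqrt[p]{f}$, and by Lemma~\ref{lem:BK}(c) they are multiples of $\{f\}$ modulo $p$.

This already holds over a field $E'=E''(\varpi)$, where $E''/E$ is finite unramified, $\varpi^e=y_0$ and $p\nmid e$. After multiplying $f$ by a $p$-th power, we have $f=\varpi^af_0$ with $f_0$ a unit and $0\le a<p$.

Let $\kappa$ be the residue field of $E'$. It still has the $p$-basis $y_1,\dots,y_{q-1}$. By Cohen's theorem, the ring $A=\OO_{E'}/p$ is $\kappa[\varpi]/(\varpi^b)$, where $b\ge3pe$ and the coefficient field contains $y_1,\dots,y_{q-1}$. Every element of $A$ is uniquely a sum
\[
\sum_{j,\beta}c_{j,\beta}^{\,p}\,y^\beta\varpi^j,\qquad c_{j,\beta}\in\kappa,\quad0\le j<b,\quad\beta\in\{0,\dots,p-1\}^{q-1}.
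\]

Let $\Omega^\bullet$ be the exterior algebra over $A$ on closed generators $\dlog\varpi,\dlog y_1,\dots,\dlog y_{q-1}$, with differential
\[
d(c^py^\beta\varpi^j)=c^py^\beta\varpi^j\Big(j\dlog\varpi+\sum_i\beta_i\dlog y_i\Big).
\]
Let $\omega\in\Omega^q$ be the product of the generators. From the formula for $d$ we see that
\begin{equation}\label{eq:exact}
\text{if }\Big(\sum c_{j,\beta}^{\,p}y^\beta\varpi^j\Big)\omega\text{ is exact, then }c_{j,0}=0\text{ whenever }p\mid j .
\end{equation}

For a unit $u$, put $\dlog(\varpi^ju)=j\dlog\varpi+du/u$. These forms are closed, and $dg=g\dlog g$ for nonzero integral $g$. If $g\neq0,1$ is integral, then $g\dlog g+(1-g)\dlog(1-g)=0$, and one of the two coefficients is a unit. This gives the Steinberg relation. For nonintegral $g$ it follows from $1-g=-g(1-g^{-1})$. Thus $\dlog$ defines a ring homomorphism $K_*(E')/p\to\Omega^\bullet$.

Since $\sigma_\alpha=\{f\}\eta_\alpha$ for some $\eta_\alpha$, the form $f\dlog\sigma_\alpha=d(f\dlog\eta_\alpha)$ is exact. Up to factors in $\mathbb F_p^\times$, these forms are
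\[
f\omega\quad(\alpha=0),\qquad \frac{fg_\alpha}{1-g_\alpha}\,\omega\quad(\alpha\ne0).
\]

Write the residue of $f_0$ as $\sum c_\beta^py^\beta$, and fix $\beta$ with $c_\beta\ne0$. Choose $\alpha$ such that $p$ divides $e\alpha_0+a$ and all the $\alpha_i+\beta_i$ with $i\ge1$. If $\alpha=0$, then $f\omega$ has $c_{0,0}\ne0$. If $\alpha\ne0$, the corresponding form has leading exponent $j=a+e(p+\alpha_0)$. This exponent is divisible by $p$ and less than $3pe\le b$, and $c_{j,0}\ne0$. Both cases contradict \eqref{eq:exact}.
\end{proof}

\begin{cor}\label{cor:exact}
Let $K$ be a complete discretely valued field with residue field $k$, and let $\ell\ne\ch K$ be a prime with $\cd_\ell K<\infty$. The following are equivalent.
\begin{enumerate}
\item For every finitely generated extension $F/K$, every finite subset of $H^{\cd_\ell F}(F,\mu_\ell)$ has a common splitting field of degree $\ell$.
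\item Either $\ell\ne\ch k$, or $\ell=\ch k$ and $\cd_\ell K=2+\log_\ell[k:k^\ell]$.
\end{enumerate}
\end{cor}

\begin{proof}
If (b) holds, then $\cd_\ell F=c_\ell(k)+d+1$, where $d=\trdeg_KF$, and Corollary~\ref{cor:index}(b) gives (a).

Otherwise $\ell=p=\ch k$, and Theorem~\ref{thm:kato} gives $\cd_pK=r+1$, where $[k:k^p]=p^r$. Choose a finite extension of $K$ that contains $\mu_p$ and has absolute ramification index at least $3p$. Any function field $F$ in $d$ variables over it has $\cd_pF=r+d+1$. Theorem~\ref{thm:sharp} shows that (a) fails for $F$.
\end{proof}

\section{Open questions}\label{sec:open}

Conjecture 5.1 of \cite{DPRU} predicts that if indices are bounded in the top $\mu_\ell$-cohomology of a field, then they are also bounded for the function field of a curve over it. Corollary~\ref{cor:index} confirms this, with the optimal bound $\ell$, for finitely generated fields. It also confirms it for fields finitely generated over a complete field that satisfies Corollary~\ref{cor:exact}(b). We have not proved the conjecture for arbitrary fields.

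Theorem~\ref{thm:sharp} concerns several classes at once, so it leaves the following question unanswered.

\begin{ques}
Let $K$ be complete and discretely valued of mixed characteristic $(0,p)$, with $[k:k^p]=p^r$ and $\cd_pK=r+1$. Let $F$ be a function field in $d$ variables over $K$. Does every class in $H^{r+d+1}(F,\mu_p)$ have index dividing $p$?
\end{ques}

For $k$ algebraically closed, $F$ is a $C_{d+1}$-field, and this is a case of Krashen's conjecture \cite[Conjecture 1]{Kra}. By Theorem~\ref{thm:sharp}, it cannot be settled in general by writing a class as an arbitrary sum of symbols and finding a common slot for the summands.

\begin{thebibliography}{HHK23}

\bibitem[Ber]{Ber} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[BG]{BG} R.~Bieri and J.~R.~J.~Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. \textbf{347} (1984).

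\bibitem[Blo]{Blo} S.~Bloch, \emph{The moving lemma for higher Chow groups}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem[BK]{BK} S.~Bloch and K.~Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES \textbf{63} (1986).

\bibitem[CT]{CT} A.~Chapman and J.-P.~Tignol, \emph{Linkage of Pfister forms over $\mathbb C(x_1,\dots,x_n)$}, arXiv:1903.02776.

\bibitem[CLS]{CLS} D.~Cox, J.~Little and H.~Schenck, \emph{Toric varieties}, Amer. Math. Soc., 2011.

\bibitem[DPRU]{DPRU} S.~Dijols, R.~Parimala, S.~Ramdorai and C.~Ure, \emph{Period-index in top cohomology over semiglobal fields}, arXiv:2312.03934.

\bibitem[Dut]{Dut} S.~Dutta, \emph{Period-index bounds for higher cohomology groups over complete discretely valued fields}, arXiv:2612.22305.

\bibitem[HHK14]{HHK14} D.~Harbater, J.~Hartmann and D.~Krashen, \emph{Local-global principles for Galois cohomology}, Comment. Math. Helv. \textbf{89} (2014).

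\bibitem[HHK23]{HHK23} D.~Harbater, J.~Hartmann and D.~Krashen, \emph{Bounding cohomology classes over semiglobal fields}, arXiv:2203.06770.

\bibitem[Jan]{Jan} U.~Jannsen, \emph{Hasse principles for higher-dimensional fields}, Ann. of Math. \textbf{183} (2016).

\bibitem[Kat]{Kat} K.~Kato, \emph{Galois cohomology of complete discrete valuation fields}, in: Algebraic $K$-theory, Part II, Lecture Notes in Math. 967, Springer, 1982.

\bibitem[KS]{KS} M.~Kerz and S.~Saito, \emph{Cohomological Hasse principle and motivic cohomology for arithmetic schemes}, Publ. Math. IH\'ES \textbf{115} (2012).

\bibitem[Kra]{Kra} D.~Krashen, \emph{Period and index, symbol lengths, and generic splittings in Galois cohomology}, Bull. Lond. Math. Soc. \textbf{48} (2016).

\bibitem[Lev]{Lev} M.~Levine, \emph{Bloch's higher Chow groups revisited}, Ast\'erisque \textbf{226} (1994).

\bibitem[Meh]{Meh} V.~Mehmeti, \emph{Patching over Berkovich curves and quadratic forms}, Compos. Math. \textbf{155} (2019).

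\bibitem[PS10]{PS10} R.~Parimala and V.~Suresh, \emph{The $u$-invariant of the function fields of $p$-adic curves}, Ann. of Math. \textbf{172} (2010).

\bibitem[PS16]{PS16} R.~Parimala and V.~Suresh, \emph{Degree three cohomology of function fields of surfaces}, arXiv:1012.5367.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Sur]{Sur} V.~Suresh, \emph{Third Galois cohomology group of function fields of curves over number fields}, Algebra Number Theory \textbf{14} (2020).

\bibitem[Tat]{Tat} J.~Tate, \emph{Relations between $K_2$ and Galois cohomology}, Invent. Math. \textbf{36} (1976).

\bibitem[Tev]{Tev} J.~Tevelev, \emph{Compactifications of subvarieties of tori}, Amer. J. Math. \textbf{129} (2007).

\bibitem[Tot]{Tot} B.~Totaro, \emph{Milnor $K$-theory is the simplest part of algebraic $K$-theory}, $K$-Theory \textbf{6} (1992).

\bibitem[Voe03]{Voe03} V.~Voevodsky, \emph{Motivic cohomology with $\Z/2$-coefficients}, Publ. Math. IH\'ES \textbf{98} (2003).

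\bibitem[Voe11]{Voe11} V.~Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. \textbf{174} (2011).

\bibitem[Wad]{Wad} A.~Wadsworth, \emph{$p$-Henselian fields: $K$-theory, Galois cohomology, and graded Witt rings}, Pacific J. Math. \textbf{105} (1983).

\end{thebibliography}

\end{document}
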